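\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Bin}{\mathrm{Bin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Percolation on random graphs with an arbitrary degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bond and site percolation on a uniformly random simple graph with a given degree sequence. We give a necessary and sufficient condition for the absence of a giant component, which is the same for the two processes. It holds for every degree sequence and every retention probability bounded away from $1$, including probabilities that tend to $0$. Provided that a star of linear order is unlikely to survive, we also show that the giant component is unique and we find its asymptotic order. This is given by a branching process built from the maximum entropy matrix of the degree sequence, and in general it differs from the prediction of the configuration model.
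\end{abstract}

\section{Introduction}

Percolation asks how much of a graph holds together when its edges (\emph{bond percolation}) or its vertices (\emph{site percolation}) fail independently. On a large finite graph, the first question is whether some component contains a positive proportion of the remaining vertices. Such a component is called \emph{giant}. The threshold for its appearance is known, for example, for regular expanders of large girth~\cite{ABS} and for convergent sequences of dense graphs~\cite{BBCR}.

In this paper the underlying graph is chosen uniformly among the simple graphs with given degrees. Goerdt~\cite{Goe} treated bond percolation in the regular case. Fountoulakis~\cite{F}, building on the criterion of Molloy and Reed~\cite{MR}, considered degree distributions converging to a limit with generating function $L$. He proved that both critical probabilities equal $L'(1)/L''(1)$, assuming that the second moments converge and that the maximum degree is at most $n^{1/9}$. Janson~\cite{J} and Bollob\'as and Riordan~\cite{BR} weakened these hypotheses and found the order of the giant component. The latter paper needs only convergence and uniform integrability of the degrees.

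Without percolation, Joos, Perarnau, Rautenbach and Reed~\cite{JPRR} decided the existence of a giant component for essentially all degree sequences. With percolation the picture has remained partial. Fountoulakis, Joos and Perarnau~\cite{FJP} gave a rough characterisation for bond percolation when the average degree is bounded. Southwell and Wormald~\cite{SW} found the threshold for site percolation when the maximum degree is somewhat below the square root of the number of edges and the retention probability is not too small. Lichev, Mitsche and Perarnau~\cite{LMP} studied bond percolation with unbounded average degree. They exhibited several new threshold phenomena and left the classification of all degree sequences open. We give this classification for components of linear order.

Let $\dd=(d_1,\dots,d_n)$, depending on $n$, be the degree sequence of some simple graph on $V=\{1,\dots,n\}$. Let $m$ be its number of edges and $\Delta$ its maximum degree, and let $G$ be a uniformly random simple graph with these degrees. We treat the two kinds of percolation together. The graph $G_{p,q}$ is obtained by retaining each vertex with probability $q=q(n)>0$ and each edge between retained vertices with probability $p=p(n)>0$, all independently. Thus $q=1$ is bond percolation and $p=1$ is site percolation. We write
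\[
\pi=pq,\qquad N=qn,\qquad w_i=\pi d_i,
\]
and we always assume that $N\to\infty$. Let $L_1$ and $L_2$ denote the orders of the two largest components. We call $G_{p,q}$ \emph{subcritical} if $L_1(G_{p,q})/N\to0$ in probability. Our only standing restriction is
\begin{equation}\label{C1}
\liminf_{n\to\infty}\Big(1-\pi+\frac1n\big|\{i: d_i\notin\{0,2\}\}\big|\Big)>0 .
\end{equation}
This holds for every degree sequence when $\pi$ is bounded away from $1$.

Let $H(t)=-t\log t-(1-t)\log(1-t)$. Consider the symmetric matrices with entries in $[0,1]$, zero diagonal and row sums $d_1,\dots,d_n$. The \emph{maximum entropy matrix} $P$ is the unique one that maximises $\sum_{i<j}H(P_{ij})$; see~\cite{BH,CDS}. Let $\la(P)$ be its largest eigenvalue.

\begin{theorem}\label{threshold}
Assume \eqref{C1}.
\begin{itemize}
\item[(i)] If $\sum_i\min(1,w_i)=o(n)$, then $G_{p,q}$ is subcritical.
\item[(ii)] If $\liminf\frac1n\sum_i\min(1,w_i)>0$ and $\pi n\to\infty$, then $G_{p,q}$ is subcritical if and only if both of the following hold:
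\begin{align}
&\lim_{K\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i:\,w_i>K}w_i=0,\label{UI}\\
&\limsup_{n\to\infty}\frac1n\sum_{i:\,w_i\le K}w_i\big(\pi(d_i-1)-1\big)\le0\quad\text{for every }K.\label{MRc}
\end{align}
\item[(iii)] If $\pi n=O(1)$, then $G_{p,q}$ is subcritical if and only if $\limsup\pi\la(P)\le1$.
\end{itemize}
\end{theorem}

Every subsequence has a further subsequence of one of these three kinds, so the theorem decides all cases. The criterion involves $p$ and $q$ only through their product. Hence the bond and site thresholds coincide for every degree sequence.

To recover the setting of~\cite{F}, let $\pi<1$ be fixed and suppose only that the proportion of vertices of degree $k$ tends to $\la_k$ for each $k$, with $\la_0<1$. Put $L(s)=\sum\la_ks^k$. By part (ii), both critical probabilities equal $\min\{1,L'(1)/L''(1)\}$ if the degrees are uniformly integrable, and both equal $0$ otherwise.

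We next describe the order of the giant component. Let $T_i$ be the following branching process with types in $V$. The root has type $i$ and has $\Bin(d_i,\pi)$ children. Any other individual, of type $j$ say, has $\Bin(d_j-1,\pi)$ children. Each child of an individual of type $j$ independently has type $k$ with probability $P_{jk}/d_j$. Put $\theta(\pi)=\frac1n\sum_i\p[|T_i|=\infty]$. Explicitly, ignoring vertices of degree $0$, let $r$ be the largest solution in $[0,1]^n$ of the first system below; then $\theta$ is given by the second formula:
\[
r_i=1-\Big(1-\frac{\pi(Pr)_i}{d_i}\Big)^{d_i-1},\qquad
\theta(\pi)=\frac1n\sum_i\bigg[1-\Big(1-\frac{\pi(Pr)_i}{d_i}\Big)^{d_i}\bigg].
\]
We shall use the condition
\begin{equation}\label{C2}
\text{there is a set $B$ of $o(1/q)$ vertices such that }\ p\max_{i\notin B}d_i=o(n).
\end{equation}
For bond percolation this says that $p\Delta=o(n)$. In general it holds whenever $p\to0$ or $\Delta=o(n)$.

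\begin{theorem}\label{size}
Assume \eqref{C1} and \eqref{C2}. Then, in probability,
\[
\frac{L_1(G_{p,q})}{N}-\theta(\pi)\to0\qquad\text{and}\qquad\frac{L_2(G_{p,q})}{N}\to0 .
\]
\end{theorem}

In particular, under \eqref{C1} and \eqref{C2}, if no subsequence is subcritical then for some $\eps>0$ we have $L_1\ge\eps N$ with high probability (w.h.p.), that is, with probability $1-o(1)$. The case $p=q=1$ is allowed. It gives the order of the giant component of $G$ itself when $\Delta=o(n)$ and a positive proportion of the degrees lie outside $\{0,2\}$. For bond percolation with $p=c/n$, results of this kind can also be obtained by combining~\cite{BBCR} with the cut-metric approximations of~\cite{CDS,Meh}.

The matrix $P$ cannot be replaced by the matrix $(d_id_j/2m)$ of the configuration model. Take $n$ vertices of degree $1$ and $n^{1/3}$ vertices of degree $n^{2/3}$, with $p$ fixed and $q=1$. The large vertices span only $o(n)$ edges, so almost every leaf is attached to one of them. The giant component has $(p+o(1))n$ vertices, twice as many as in the configuration model.

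Neither hypothesis of Theorem~\ref{size} can simply be dropped. If all degrees are $2$ and $\pi=1$, then $L_1/n$ is not concentrated. If \eqref{C2} fails, then along a subsequence a star of order $\Omega(N)$ survives with probability bounded away from $0$, and again $L_1/N$ need not be concentrated~\cite[Example~1]{FJP}. Theorem~\ref{threshold} covers this second case, but we do not determine the distribution of $L_1$ there.

\subsection{Theorems~\ref{threshold} and~\ref{size} and power-law graphs}

Suppose that $\la_k=ck^{-\gamma}$ for $k\ge1$, that $\sum\la_k=1$, and that $\pi<1$ is fixed. If $1<\gamma\le3$, then both critical probabilities vanish, whatever the maximum degree. If $\gamma>3$, then the formula of~\cite{F} holds as long as the degrees are uniformly integrable. For $1<\gamma\le2$ the average degree diverges. If also $\Delta=o(n)$, then \eqref{dense} below and Proposition~\ref{branching} give $\theta(\pi)\to1-L(1-\pi)$. So in this range all but $o(N)$ of the non-isolated vertices of $G_{p,q}$ lie in one component.

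\section{Definitions and sketch of the proof}\label{sketch}

For $A,A'\subseteq V$ we write $d(A)=\sum_{i\in A}d_i$ and $P(A,A')=\sum_{i\in A,\,j\in A'}P_{ij}$. We pass to subsequences freely. Let $\HH=\sum_{i<j}H(P_{ij})$, and let $G^*$ be the random graph with independent edges of probabilities $P_{ij}$. For $x\in(0,\infty)^n$ define $G^x$ in the same way from $P^x_{ij}=x_ix_j/(1+x_ix_j)$, $i\neq j$. The following facts are standard. We prove them because $\dd$ may lie on the boundary of the polytope of degree sequences.

\begin{lemma}\label{matrix}
The matrix $P$ is a limit of matrices $P^x$ in which $x_i$ is a non-decreasing function of $d_i$. Each graph with degree sequence $\dd$ equals $G^*$ with probability $e^{-\HH}$.
\end{lemma}

\begin{proof}
Put $x_i=e^{t_i}$ and $\Phi(t)=\sum_{i<j}\log(1+e^{t_i+t_j})-\langle \dd,t\rangle$. We have
\begin{equation}\label{gibbs}
\log(1+e^s)\ge H(u)+su\qquad(0\le u\le1),
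\end{equation}
with equality when $u=e^s/(1+e^s)$. Hence $\Phi\ge\HH$, and $\Phi(t)=\sum_{i<j}H(P^x_{ij})+\langle t,\nabla\Phi(t)\rangle$. Let $t$ be the unique minimiser of $\Phi(t)+\eps|t|^2$. Exchanging two coordinates shows that $t_i$ is a non-decreasing function of $d_i$. As $\eps\to0$ we have $\eps|t|^2\to0$. So both $\nabla\Phi(t)=-2\eps t$ and $\langle t,\nabla\Phi(t)\rangle$ tend to $0$. Every limit point of $P^x$ therefore has row sums $\dd$ and entropy at least $\HH$. Thus $P^x\to P$ and $\Phi(t)\to\HH$. Finally, each graph with degree sequence $\dd$ equals $G^x$ with probability $e^{-\Phi(t)}$.
\end{proof}

So $G$ is $G^*$ conditioned on its degrees. Also, for $j,k\ne i$ we have $P_{ij}\le P_{ik}$ if $d_j\le d_k$, with equality if $d_j=d_k$. We record three further consequences. For distinct $a,b,i,j$, the identity $P_{ab}P_{ij}(1-P_{ai})(1-P_{bj})=P_{ai}P_{bj}(1-P_{ab})(1-P_{ij})$ gives
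\begin{equation}\label{switch}
P_{ab}P_{ij}(1-P_{ai}-P_{bj})\le P_{ai}P_{bj}.
\end{equation}
Summing over $i,j$ in a set $U$ of maximum degree $\Delta_U$, we obtain
\begin{equation}\label{entry}
P_{ab}\big(P(U,U)-(d_a+d_b)(\Delta_U+2)\big)\le d_ad_b .
\end{equation}
Finally, if $Z=\{j:d_j>t\}$, $a\notin Z$ and $d_a\le d_i$, then
\begin{equation}\label{mlr}
d_aP(i,Z)\le(d_i+1)P(a,Z).
\end{equation}
To see this, give $P^x$ the diagonal entries $x_j^2/(1+x_j^2)$, which adds at most $1$ to each row sum. As $e^s/(1+e^s)$ is log-concave, $P^x_{ak}P^x_{ij}\le P^x_{aj}P^x_{ik}$ for $j\in Z$ and $k\notin Z$. Sum over $j$ and $k$, add $P^x(a,Z)P^x(i,Z)$ to both sides, and pass to the limit.

As in~\cite{BR}, we first count the vertices in small components and then show that the large components have merged. We measure small components by a ``ghost field'' $h\in(0,1)$, as in~\cite{AB}. For a graph $F$, let $n_{\ge K}(F)$ be the number of vertices in components of order at least $K$. Summing over the components $C$ of $F$, put
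\[
Y_h(F)=\sum_C|C|(1-h)^{|C|},\qquad\text{and let}\qquad M_h(\pi)=1-\frac1n\sum_i\ex(1-h)^{|T_i|}.
\]
Clearly $M_h(\pi)\ge\theta(\pi)$. Theorem~\ref{size} rests on three propositions.

\begin{proposition}\label{small}
Assume \eqref{C2}. For fixed $h$, we have $Y_h(G_{p,q})/N-(1-M_h(\pi))\to0$ in probability.
\end{proposition}

\begin{proposition}\label{large}
For all $\eps,\eta\in(0,1)$ there are $K$, $n_0$ and $\gamma>0$ such that, whenever $n\ge n_0$ and $p\Delta\le\gamma n$,
\[
\ex L_1(G_{p,1})\ge\ex\, n_{\ge K}(G_{(1-\eta)p,1})-\eps n .
\]
\end{proposition}

\begin{proposition}\label{branching}
Assume \eqref{C1} and $\pi\Delta=o(n)$. If $h=h(n)\to0$, then $M_h(\pi)-\theta((1-h)\pi)\to0$.
\end{proposition}

Note that \eqref{C2} implies $\pi\Delta=o(n)$, since $q\to0$ along any subsequence on which $B\neq\emptyset$. Section~\ref{count} gives a lower bound on the probability that $G^*$ has degree sequence $\dd$. We use it in Section~\ref{smallsec} to prove Proposition~\ref{small}. Propositions~\ref{large} and~\ref{branching} are proved in Sections~\ref{largesec} and~\ref{bpsec}, and Theorem~\ref{threshold} in Section~\ref{thrsec}.

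\begin{proof}[Proof of Theorem~\ref{size}]
Fix $\eps>0$. By Proposition~\ref{branching} and a diagonal argument, there is a fixed $\eta>0$ such that for large $n$
\[
\theta((1-\eta)\pi)\le\theta(\pi)\le M_\eta(\pi)\le\theta((1-\eta)\pi)+\eps .
\]
Let $S$ be the set of retained vertices, so that $|S|=(1+o(1))N$ w.h.p. For any graph on $S$,
\begin{equation}\label{sandwich}
\big(1-(1-h)^K\big)n_{\ge K}\le|S|-Y_h\le n_{\ge K}+hK|S| .
\end{equation}
Taking $h=\eta$ and $K$ large, Proposition~\ref{small} shows that w.h.p.
\begin{equation}\label{upper}
L_1+L_2\le n_{\ge K}+2K\le(\theta(\pi)+2\eps)N .
\end{equation}

Now take $K$ and $\gamma$ from Proposition~\ref{large}. W.h.p.\ $S\cap B=\emptyset$. A retained vertex $i\notin B$ has $\Bin(d_i,q)$ neighbours in $S$, and $qd_i=o(N/p)$. By Chernoff's bound, the expected number of such vertices with at least $\gamma N/2p$ neighbours in $S$ is at most $Ne^{-\gamma N/2}=o(1)$. Given $S$ and the degree sequence of $G[S]$, the graph $G[S]$ is uniform, so w.h.p.\ Proposition~\ref{large} applies to it. Using also \eqref{sandwich} with $h=\eps/K$, and Proposition~\ref{small} with $(1-\eta)p$ in place of $p$, we get
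\[
\ex L_1(G_{p,q})\ge\big(M_h((1-\eta)\pi)-2\eps-o(1)\big)N\ge(\theta(\pi)-3\eps-o(1))N .
\]
The variables $L_1/N\le|S|/N$ are uniformly integrable and $\eps$ is arbitrary. Together with \eqref{upper} this proves the theorem.
\end{proof}

\section{Counting graphs with given degrees}\label{count}

Let $\psi(k)=k^ke^{-k}/k!$, with $\psi(0)=1$. Note that $1/\psi(k)\le2k+1$.

\begin{lemma}\label{enum}
The graph $G^*$ has degree sequence $\dd$ with probability at least $e^{-7m^{3/4}}\prod_i\psi(d_i)$.
\end{lemma}

The first half of the proof is Gurvits's capacity method~\cite{Gur}. The comparison of digraphs with pairs of graphs, and the parity argument in operation (3) below, appear in work of Mehrdad~\cite{Meh}. His bound loses a factor $\exp(O(n\log n\log(2+m/n)))$, which is too much for us when the average degree is small, so we count the repairs differently. Related inequalities appear in~\cite{haf}. We prove the form that we need and claim no priority for it.

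\begin{proof}
Let $g$ be the number of graphs with degree sequence $\dd$. Let $\vec g$ be the number of $0$--$1$ matrices with zero diagonal and with row and column sums $\dd$, regarded as digraphs. By Lemma~\ref{matrix} it suffices to show that
\begin{equation}\label{two}
\vec g\ge e^{2\HH}\prod_i\psi(d_i)^2\qquad\text{and}\qquad g^2\ge e^{-14m^{3/4}}\vec g .
\end{equation}

Let $f(t)=\sum a_jt^j$ be real-rooted with non-negative coefficients. We claim that
\[
a_k\ge\psi(k)\inf_{t>0}f(t)/t^k .
\]
By Newton's inequalities, $b_j=j!a_j$ is log-concave with no internal zeros. If $a_k=0$ the infimum is $0$, and the case $k=0$ is clear. Otherwise there is $\rho>0$ with $b_j\le b_k\rho^{j-k}$ for all $j$. Then $f(t)\le b_k\rho^{-k}e^{\rho t}$, and we take $t=k/\rho$.

Now $\vec g$ is the coefficient of $x^{\dd}y^{\dd}$ in $\prod_{i\ne j}(1+x_iy_j)$. This polynomial has no zero with all $x_i$ in the upper and all $y_j$ in the lower half-plane. By the Gauss--Lucas and Hurwitz theorems, differentiating or giving a variable a real value preserves this property, unless it produces the zero polynomial. So we may extract the coefficient one variable at a time and apply the claim at each step. By \eqref{gibbs}, $\prod_{i\ne j}(1+x_iy_j)\ge e^{2\HH}x^{\dd}y^{\dd}$ for positive $x,y$. The first part of \eqref{two} follows.

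Define a \emph{system} to be a set of \emph{double} pairs of vertices together with a family of directed closed trails, subject to two conditions. No pair of vertices is used twice, whether as a double pair or by a trail in either direction. If the trails visit $i$ a total of $k_i$ times, then $i$ lies in $d_i-k_i$ double pairs. Give the system weight $\prod_i1/k_i!$.

In a digraph counted by $\vec g$, declare the $2$-cycles double and match the remaining in-arcs to the remaining out-arcs at each vertex. This shows that the total weight of all systems is $\vec g$. For an ordered pair of graphs with degree sequence $\dd$, declare the common edges double, and at each vertex match the remaining edges of the first graph to those of the second. This produces alternately coloured closed trails. An even closed trail has two alternating colourings and two directions. So the systems in which all trails have even length have total weight $g^2$.

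The total length of the trails in a system is even and at most $2m$. Let $W_s$ be the weight of the systems with $2s$ odd trails, so that $W_0=g^2$. If $s\ge1$, such a system has at least $s^2/4$ pairs $\{T,T'\}$ of odd trails of length at most $2m/s$. For each of these pairs we perform one of the following operations.
\begin{itemize}
\item[(1)] If $T$ and $T'$ share a vertex, splice them together there.
\item[(2)] Otherwise, if a third trail contains an arc joining $T$ and $T'$, splice $T$ and $T'$ into it at the two ends of that arc.
\item[(3)] Otherwise every pair with one vertex in each trail is double or unused. Write $T=(u_t)$ and $T'=(v_t)$ periodically. The sequence of pairs $u_tv_{-t}$ has the odd period $|T||T'|$, so two consecutive terms $u_tv_{-t}$ and $u_{t+1}v_{-t-1}$ are both double or both unused. Replace the arcs $u_t\to u_{t+1}$ and $v_{-t-1}\to v_{-t}$ by $u_t\to v_{-t}$ and $v_{-t-1}\to u_{t+1}$. If the two new pairs were double, make the two old pairs double in their place.
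\end{itemize}
Each operation gives a system of the same weight with $2s-2$ odd trails. To undo it, it suffices to know which of four kinds it was (counting (3) twice), one arc of the new system, and the lengths of $T$ and $T'$. Hence
\[
\frac{s^2}4W_s\le4\cdot2m\Big(\frac{2m}s\Big)^2W_{s-1},\qquad\text{so}\qquad W_s\le\frac{(128m^3)^s}{(s!)^4}W_0 .
\]
Summing over $s$ gives $\vec g\le W_0\exp\big(4(128m^3)^{1/4}\big)\le g^2e^{14m^{3/4}}$.
\end{proof}

\section{Small components}\label{smallsec}

In this section we prove Proposition~\ref{small}. Implicit constants may depend on $h$. For a fixed graph $\Gamma$ on $V$, let $y(\Gamma)=\ex Y_h(\Gamma_{p,q})$.

\begin{lemma}\label{var}
If $\Gamma$ has maximum degree $\Delta'$, then $\mathrm{Var}\,Y_h(\Gamma_{p,q})=O(N(1+\pi\Delta'))$.
\end{lemma}

\begin{proof}
In this proof $d_u$ and $w_u$ refer to $\Gamma$. The function $\chi(k)=k(1-h)^k$ is subadditive and at most $1/h$, and $\chi(k)^2=O((1-h)^k)$. Let $\chi_u$ be the value of $\chi$ at the order of the component of $u$. Suppose we condition on $u$ being retained and on the states of at most two of its neighbours and the edges to them. Then $u$ still has at least $\Bin(d_u-2,\pi)$ neighbours, so $\ex\chi_u^2=O(e^{-hw_u})$.

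We apply the Efron--Stein inequality. An edge $uv$ matters only if both its ends are retained. It then changes $Y_h$ by at most $\chi_u+\chi_v$, computed without that edge. So the edges contribute $O(pq^2\sum_ud_ue^{-hw_u})=O(N)$.

A vertex $j$ changes $Y_h$ by at most $1/h+\sum_{u\sim j}I_u\chi_u$. Here $I_u$ indicates that $u$ and the edge $uj$ are retained, and $\chi_u$ is computed without $j$. We have
\[
\ex\Big(\sum_{u\sim j}I_u\chi_u\Big)^2\le\sum_{u,u'\sim j}\ex\big[I_uI_{u'}\chi_u^2\big]=O\Big((1+\pi\Delta')\sum_{u\sim j}\pi e^{-hw_u}\Big).
\]
Multiplying by $q$ and summing over $j$ gives the result, since $w_ue^{-hw_u}\le 1/h$.
\end{proof}

W.h.p.\ no vertex of $B$ is retained, and $y(G)-y(G-B)=o(N)$ because $0\le Y_h\le|S|$. So Lemma~\ref{var}, applied to $G-B$, shows that $Y_h(G_{p,q})=y(G)+o(N)$ w.h.p. It remains to prove that $y(G)/N-(1-M_h(\pi))\to0$ in probability. Passing to a subsequence, we may assume that one of the following three cases holds.

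\subsection{The case $\pi m/n\to\infty$}

Let $U=\{i:w_i\le K\}$, with $K$ fixed, and let $a,b\in U$ be distinct. By \eqref{entry} applied to the set $V$, we have $P_{ab}\le d_ad_b/m$ for large $n$. The same bound holds for $\p[ab\in G]$. Indeed, if $ab$ is an edge, there are at least $2m-(d_a+d_b+2)n\ge m$ oriented edges $ij$ for which $ab,ij$ can be replaced by $ai,bj$. Each resulting graph arises in at most $d_ad_b$ ways. Consequently $\pi P(U,U)$ and $\pi\,\ex e(G[U])$ are both at most $K^2n^2/(\pi m)=o(n)$.

Isolated vertices contribute exactly $\frac{1-h}n\sum_i(1-\pi)^{d_i}$ to $y(G)/N$, and childless roots contribute the same to $1-M_h(\pi)$. Put $\epsilon_u=(1-h\pi)^{d_u-1}$. Given that an edge $uv$ is present in $G_{p,q}$, its component $C$ satisfies $\ex(1-h)^{|C|}\le\min(\epsilon_u,\epsilon_v)$. So the non-isolated vertices contribute at most
\[
\frac{\pi}n\sum_{(u,v):\,uv\in G}\min(\epsilon_u,\epsilon_v)\le\frac{2\pi e(G[U])}n+2\sup_{w\ge K}we^{-h(w-1)}
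\]
to $y(G)/N$. The same bound holds for the branching process, with $P(U,U)$ in place of $2e(G[U])$. Letting $K\to\infty$ settles this case. It also shows that here
\begin{equation}\label{dense}
M_h(\pi)=1-\frac{1-h}n\sum_i(1-\pi)^{d_i}+o(1).
\end{equation}

\subsection{The case $\pi\to0$ and $\pi m=O(n)$}\label{caseA}

Adding an edge to $\Gamma$ changes $y(\Gamma)$ by at most $c=2pq^2/h$. So the edge-exposure martingale of $y(G^*)$ has increments at most $c$ and total conditional variance at most $c^2m$. Freedman's inequality~\cite{Fre} gives
\[
\p\big[|y(G^*)-\ex y(G^*)|\ge\eps N\big]\le2\exp\Big(-\frac{\eps^2N^2}{2c^2m+c\eps N}\Big)=e^{-\Omega(n/\pi)}.
\]
By Lemma~\ref{enum} and Jensen's inequality, $G^*$ has degree sequence $\dd$ with probability at least
\[
\exp\big(-7m^{3/4}-n\log(1+4m/n)\big)=e^{-o(n/\pi)} .
\]
Hence $y(G)=\ex y(G^*)+o(N)$ w.h.p. It remains to compare $T_i$ with the component of a retained vertex $i$ in $G^*_{p,q}$, for a uniformly random $i$.

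Fix $k$ and $K$, and let $U=\{j:w_j\le K\}$. Components and trees of order at least $k$ contribute at most $(1-h)^k$. A vertex or individual outside $U$ has fewer than $k$ neighbours with probability tending to $0$ as $K\to\infty$. Such a vertex shares a component of order less than $k$ with fewer than $k$ roots. So we may neglect components and trees of order less than $k$ that leave $U$. It therefore suffices to couple the two breadth-first searches, with failure probability $o(1)$, until they have found $k$ vertices or a vertex outside $U$.

Let $T'_i$ be the following process. An individual of type $j$ has, independently for each $l$, a \emph{candidate} of type $l$ with probability $pP_{jl}$. Each candidate becomes a child with probability $q$. For $j\in U$, the offspring laws in $T_i$ and $T_i'$ are both within total variation distance $O(\pi(K+1))$ of independent Poisson variables with means $\pi P_{jl}$. So we may replace $T_i$ by $T'_i$.

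The search of the component of $i$ is obtained from $T'_i$ by discarding each candidate whose type has already occurred, as the root or as a candidate. So the searches differ only if some child has a type that has already occurred. Suppose that an individual of type $j\in U$ is being processed, and condition on the children found so far. The probability that one of its children repeats the type of the root or of an earlier child is at most $k\pi$. The probability that one of them repeats a rejected candidate of a given earlier individual, of type $j'$, is at most
\[
\sum_l\pi P_{jl}\cdot pP_{j'l}\le\pi|B|+Kb_{j'},\qquad\text{where }b_{j'}=\max_{l\notin B}pP_{j'l}.
\]
Here $\pi|B|=o(1)$. By the monotonicity of $P$, we have $\sum_jb_j\le1+p\max_{l\notin B}d_l=o(n)$.

The matrix $\pi P$ restricted to $U$ is symmetric with row sums at most $K$. So, for a uniformly random root and $j\in U$,
\begin{equation}\label{visits}
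\ex\big[\text{number of individuals of type $j$ in generation $t$ with all ancestors in $U$}\big]\le K^t/n ,
\end{equation}
both in $T_i$ and in $T_i'$. Hence the expected sum of $b_{j'}$ over the processed individuals is $o(1)$. The coupling fails with probability $o(1)$, as required.

\subsection{The case $\pi\to\pi_0>0$ and $m=O(n)$}

Here \eqref{C2} says that $\Delta=o(n)$. We may assume that $p$ and $q$ converge, and that the proportion of vertices of degree $k$ tends to $\la_k$. Then $\sum\la_k=1$ and $\mu=\sum k\la_k<\infty$. If $\mu=0$, almost all vertices are isolated and there is nothing to prove, so let $\mu>0$.

Put $U=\{i:1\le d_i\le K_n,\ \la_{d_i}>0\}$ and $D=d(U)$. We let $K_n\le\log n$ tend to infinity so slowly that $D=\mu n+o(n)$ and each degree occurring in $U$ is shared by at least $\omega\Delta$ vertices, for some $\omega\to\infty$. For each fixed $k$, the vertices outside $U$ of degree at most $k$ have total degree $o(n)$. As $m=O(n)$, it follows that $\prod_{i\notin U}\psi(d_i)=e^{-o(n)}$.

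By Lemmas~\ref{matrix} and~\ref{enum} we can choose $x$, with $x_i$ a function of $d_i$, such that $\sum|P^x_{ij}-P_{ij}|\le1/n$ and
\begin{equation}\label{low}
\p[G^x\text{ has degree sequence }\dd]\ge e^{-o(n)}\prod_{i\in U}\psi(d_i).
\end{equation}
Let $X=\sum_jx_j$ and $\alpha=\sum_{j\in U}x_j/X$. By symmetry, $P^x_{ij}=O(1/\omega)$ and $x_i\le X/\omega$ for $i\in U$. Hence, uniformly for $i\in U$ and $j\neq i$,
\begin{equation}\label{rank}
P^x_{ij}\sim x_ix_j,\qquad x_iX\sim d_i,\qquad \alpha X^2\sim D,\qquad x_i\sim d_i\sqrt{\alpha/D}.
\end{equation}
The product $\Pi$ of $1+x_ix_j$ over the pairs meeting $U$ therefore equals $\exp(D-\alpha D/2+o(n))$.

Fix integers $0\le a_i\le d_i$ for $i\in U$, with even sum $A=\beta D$. At most $(A-1)!!/\prod a_i!$ graphs on $U$ have these degrees, and $(A-1)!!\le2(A/e)^{A/2}$. So the probability that in $G^x$ each $i\in U$ has $a_i$ neighbours inside $U$ and $d_i-a_i$ outside is at most
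\[
\frac{2(A/e)^{A/2}}{\Pi}\prod_{i\in U}\frac{x_i^{a_i}}{a_i!}\,\frac{(x_i(1-\alpha)X)^{d_i-a_i}}{(d_i-a_i)!}
=e^{o(n)-DJ}\prod_{i\in U}\psi(d_i)\,\p[\Bin(d_i,\beta)=a_i].
\]
Here we used \eqref{rank}, and with $\phi(u,v)=u\log(u/v)-u+v\ge0$ we have
\[
J=\tfrac12\phi(\beta,\alpha)+\phi(1-\beta,1-\alpha)\ge(\beta-\alpha)^2
\]
by Pinsker's inequality. Now let $a_i$ be the degree of $i$ in $G[U]$. Divide the bound by \eqref{low}, sum over the at most $D+1$ values of $\beta$, and apply Hoeffding's inequality. We find that w.h.p.\ $\beta=\alpha+o(1)$ and, for fixed $k\ge1$ and $t$,
\[
\big|\{i\in U:d_i=k,\ a_i=t\}\big|=\la_kn\,\p[\Bin(k,\alpha)=t]+o(n).
\]

Assume that $\alpha\to\alpha_0$, and condition on the edges of $G$ that are not inside $U$. Then $G[U]$ is uniform with degree sequence $(a_i)$. We use the following estimate of McKay~\cite{McK}. If $\max a_i^2=o(A)$, then this graph contains a given graph $\Gamma$ with boundedly many edges with probability $(1+o(1))A^{-e(\Gamma)}\prod_i(a_i)_{\deg_\Gamma(i)}$, where $(a)_k$ is the falling factorial.

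Counting rooted trees by first and second moments, we see that the empirical law of the neighbourhoods in $G$, explored through $U$ only, converges in probability to that of the following tree. The root has degree $k$ with probability $\la_k$. Independently, each further edge either \emph{exits}, with probability $1-\alpha_0$, or leads to a vertex that has degree $k$ with probability $k\la_k/\mu$. If $\alpha_0=0$, the same holds simply because $G[U]$ has $o(n)$ edges.

The exits from a typical neighbourhood end at vertices whose degrees tend to infinity. These vertices are distinct. Indeed, at most $2m\Delta=o(n^2)$ pairs in $U$ have a common neighbour outside $U$. If $\alpha_0>0$, each such pair is joined in $G[U]$ by a path of bounded length and bounded degrees with probability $O(1/n)$. If $\alpha_0=0$, a typical neighbourhood is a star.

It follows that $y(G)/N$ converges in probability to $\ex(1-h)^{|C|}$. Here $C$ is the cluster of the root when each edge of the tree is kept with probability $\pi_0$, and we set $|C|=\infty$ if $C$ contains an exit.

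The quantity $1-M_h(\pi)$ has the same limit. By \eqref{rank}, for every $i\in U$ the law $(P_{ij}/d_i)_j$ is within total variation distance $o(1)$ of $(x_j/X)_j$. The latter gives mass $(1+o(1))\alpha d_j/D$ to each $j\in U$. Since $P(U,j)\le d_j$, it gives total mass $o(1)$ to the types of bounded degree outside $U$. This completes the proof of Proposition~\ref{small}.\qed

\section{Large components}\label{largesec}

We now prove Proposition~\ref{large}. We combine a count of pivotal edges, in the spirit of~\cite{ABS}, with switchings that join components, in the spirit of~\cite{JPRR}.

Write $F_s=G_{s,1}$. Call an edge of $G$ \emph{open} if it lies in $F_s$ and \emph{closed} otherwise. A component is \emph{big} if it has at least $K$ vertices and \emph{very big} if it has at least $2K$. A \emph{link} is a closed edge joining two distinct big components. Let $X$ be the number of links.

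Let $s$ increase from $0$ to $1$ in the usual monotone coupling. A big component is formed from two smaller ones at most $n/K$ times, so two big components merge at most $n/K$ times. Such mergers occur at rate $X/(1-s)$. We can therefore fix $s\in[(1-\eta)p,(1-\eta/2)p]$ with
\begin{equation}\label{links}
\ex X\le\frac{2n}{K\eta p}.
\end{equation}
Let $R$ be the number of ordered pairs of vertices lying in distinct very big components of $F_s$. Then $n_{\ge2K}(F_s)-L_1(F_s)\le\sqrt R$. By monotonicity, it suffices to show that $\ex R\le\eps^2n^2$. The proposition then holds with $2K$ in place of $K$.

By considering the centroid of a spanning tree, we see that in each very big component all vertices $v$ but at most one have the following property:
\begin{equation}\label{centroid}
\text{$v$ has an open edge to a big component of $F_s-v$.}
\end{equation}
Let $p_0=\eps^2/20$. In each of the two cases below we define certain \emph{good} vertices in very big components. We let $R'$ count the pairs in $R$ whose vertices are both good. Then $R-R'$ is at most $2n$ times the number of vertices in very big components that are not good.

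\medskip\noindent\textbf{Case 1: $p\le p_0$.}
Let $\ell=\lfloor p_0/s\rfloor$, so that $p_0/2\le\ell s\le p_0$. For a vertex $v$, let $A_v$ be the set of its neighbours in $G$ that lie in big components of $F_s-v$. Given $G$, this set is independent of the states of the edges at $v$. If $|A_v|<4\ell$, then \eqref{centroid} has probability at most $4p_0$. If $|A_v|\ge4\ell$, then with probability at least $1-2p_0$ there are $2\ell$ closed edges from $v$ to $A_v$.

Call a vertex of a very big component good if it has at least $\ell$ closed edges inside its own component. At most $2X/\ell$ vertices meet $\ell$ or more links. So the expected number of vertices in very big components that are not good is at most
\[
4p_0n+\frac nK+\frac{8n}{K\eta p_0}.
\]
For each good vertex $v$ choose $\ell$ closed edges $vv'$ inside its component, and call $v$ the \emph{owner} of these ordered pairs $(v,v')$.

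There are $\ell^2R'$ quadruples $(u,u',v,v')$ formed by two owned pairs in distinct components. For each of them we try to replace the closed edges $uu',vv'$ either by closed edges $uv,u'v'$ or by closed edges $uv',u'v$. Let $\xi=\ell n/\sqrt K$, and consider only outcomes with $X\le\xi$.

A successful replacement leaves $F_s$ and the probability of the outcome unchanged, and it creates two links. It is undone by naming these links, with orientations, and the kind of replacement. So the expected number of quadruples for which one succeeds is at most $8(\xi+2)^2$.

If neither replacement gives a simple graph, then some vertex $a$ of one pair is joined by links to both ends of the other pair, and in particular to its owner. There are at most $2\xi$ choices for this oriented link, $\ell$ for the pair with the given owner, and $2n$ for an owned pair containing $a$. Allowing for the two orders, there are at most $8\xi\ell n$ such quadruples. Thus
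\[
\ex[R';X\le\xi]\le8\Big(\frac n{\sqrt K}+2\Big)^2+\frac{8n^2}{\sqrt K}.
\]
By \eqref{links}, $\p[X>\xi]\le4/(\eta p_0\sqrt K)$. Altogether $\ex R\le8p_0n^2+O_{\eps,\eta}(n^2/\sqrt K+n)$. This is at most $\eps^2n^2$ when $K$ and $n$ are large.

\medskip\noindent\textbf{Case 2: $p>p_0$.}
Now $s\ge s_0=(1-\eta)p_0$, $1-s\ge\eta/2$ and $\Delta\le\gamma n/p_0$. Call $(u,u')$ a \emph{test pair} if $uu'$ is open and $u'$ lies in a big component of $F_s-uu'$. Give it weight $1/d_u$. Fix a small $\delta\le s_0/4$. Call a vertex $u$ of a very big component good if its test pairs $(u,u')$ have total weight at least $\delta$.

Suppose that $u$ lies in a very big component and satisfies \eqref{centroid}, but is not good. Then $d_u>1/\delta$. Every open edge at $u$ that is not a bridge of $F_s$ gives a test pair. So $u$ either has fewer than $sd_u/2$ open edges or meets at least $sd_u/4\ge s_0/4\delta$ bridges. The first event has probability at most $4\delta/s_0$, by Chebyshev's inequality. The second holds for at most $8\delta n/s_0$ vertices, as there are fewer than $n$ bridges. Hence
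\[
\ex R\le\ex R'+\Big(\frac{24\delta}{s_0}+\frac2K\Big)n^2 .
\]

Next, $\delta^2R'$ is at most the sum of $1/(d_ud_v)$ over test pairs $(u,u')$ and $(v,v')$ lying in distinct components. Suppose first that neither $uv$ nor $u'v'$ is an edge of $G$. Replace the open edges $uu',vv'$ by closed edges $uv,u'v'$. The old outcome is at most $4/\eta^2$ times as likely as the new one, and in the new one $u'v'$ is a link. In any graph, the sum of $1/(d_ud_v)$ over oriented edges is at most $n$. So these terms have expected sum at most $8n\,\ex X/\eta^2$.

For the other terms, put $\omega(a)=1+\sum_{u\sim a}1/d_u$, where adjacency is in $G$. Then $\omega(a)\le\Delta+1$ and $\sum_a\omega(a)\le2n$. These terms sum to at most $2\sum\omega(a)\omega(b)$, taken over the closed edges $ab$ that join distinct components. Given $G$, an edge is of this kind with probability $(1-s)/s$ times the probability that it is a bridge of $F_s$. The bridges form a forest, so the sum of $\omega(a)\omega(b)$ over bridges is at most $(\Delta+1)\sum_a\omega(a)$. Therefore
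\[
\delta^2\,\ex R'\le\frac{16n^2}{K\eta^3p_0}+\frac{4(\Delta+1)n}{s_0}.
\]
We choose $\delta$ small, and then $K$ and $n_0$ large and $\gamma$ small. This gives $\ex R\le\eps^2n^2$.\qed

\section{The branching process}\label{bpsec}

In this section we prove Proposition~\ref{branching}. Types of degree $0$ contribute at most $h$, and we ignore them. Let $V_1$, $V_2$ and $V_3$ be the sets of vertices of degree $1$, $2$ and at least $3$, and let $V'=V_2\cup V_3$. The function
\[
f_i(t)=1-(1-t/d_i)^{d_i-1}
\]
is non-decreasing and concave on $[0,d_i]$, with $f_i(0)=0$ and $f_i'\le1$.

For a parameter $\sigma<1$ in place of $\pi$, let $r_i$ be the probability that a non-root individual of type $i$ has infinitely many descendants. Put $y=\sigma Pr$, so that $r_i=f_i(y_i)<1$. Every vector $v\in[0,1]^n$ satisfying $v_i\le f_i(\sigma(Pv)_i)$ for all $i$ is at most $r$. For $i\in V'$ put $c_i=f_i'(y_i)$, and note that $1-r_i\le2c_i$. The next lemma is the familiar fact that the process conditioned on extinction is not supercritical; compare~\cite{BJR}.

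\begin{lemma}\label{dual}
If $\xi$ is supported on $V'$, then $\sigma\langle\xi,P\xi\rangle\le\sum_{i\in V'}\xi_i^2/c_i$.
\end{lemma}

\begin{proof}
Otherwise the matrix $(\sigma c_iP_{ij})_{i,j\in V'}$, which is similar to $(\sigma\sqrt{c_ic_j}P_{ij})$, has a non-negative eigenvector $\zeta$ with eigenvalue greater than $1$. For small $t>0$, the vector $v=r+t\zeta$ then satisfies $v_i\le f_i(\sigma(Pv)_i)$ for all $i$. This contradicts the maximality of $r$.
\end{proof}

Now take $\sigma=(1-h)\pi$. For the process with parameter $\pi$, let $1-r'_i$ be the expectation of $(1-h)^{|T|}$, where $T$ is the subtree rooted at a non-root individual of type $i$. With $y'=\pi Pr'$ we have
\[
r'\ge r\qquad\text{and}\qquad1-r_i'=(1-h)(1-f_i(y_i')).
\]
On $V_1$ we have $r_i=0$ and $r_i'=h$. Let $u$ equal $r'-r$ on $V'$ and $0$ elsewhere, so that $0\le u_i\le\min(1,2c_i)$ on $V'$. Put $z=\sigma Pu$ and $\ell_i=P(i,V_1)$. Then $\sum\ell_i\le n$ and $(1-h)y_i'=y_i+z_i+\sigma h\ell_i$. By the properties of $f_i$, the quantity $\tau_i=r_i'-f_i(y_i+z_i)$ satisfies
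\[
0\le\tau_i\le h+\frac h{1-h}+h\ell_i,\qquad\text{so}\qquad\sum_{i\in V'}\tau_i=o(n).
\]
The main step is to show that
\begin{equation}\label{energy}
\sum_iu_iz_i=o(n).
\end{equation}

For $i\in V'$ write $f_i(y_i+z_i)-f_i(y_i)=c_i(z_i-\kappa_i)$, where $\kappa_i\ge0$ by concavity. Then $u_i=c_i(z_i-\kappa_i)+\tau_i$. With all sums taken over $V'$, Lemma~\ref{dual} gives
\[
\sum u_iz_i\le\sum\frac{u_i^2}{c_i}=\sum u_iz_i-\sum u_i\kappa_i+\sum\frac{u_i\tau_i}{c_i}.
\]
Hence $\sum u_i\kappa_i\le2\sum\tau_i=o(n)$. For $i\in V_3$ we have $f_i'(y_i+t)\le c_ie^{-t/3}$, so $\kappa_i\ge\int_0^{z_i}(1-e^{-t/3})\,dt$. Thus for every $\eps>0$ we have $z_i\le\eps+O_\eps(\kappa_i)$, and it follows that $\sum_{V_3}u_iz_i=o(n)$.

On $V_2$ we have $z_i\le2$, so we may assume that $|V_2|=\Omega(n)$. All $i\in V_2$ have the same value $P(i,V_2)=2\beta$. Also $u_i=z_i/2+\tau_i$, so $2u_i^2\le u_iz_i+2\tau_i$. Therefore
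\[
\sum_{V_2}u_iz_i\le2\sigma\beta\sum_{V_2}u_i^2+\sum_{V_3}u_iz_i\le\pi\beta\sum_{V_2}u_iz_i+o(n).
\]
This proves \eqref{energy}, unless $\pi\to1$ and $\beta\to1$ along a subsequence. In that event, let $W=V_1\cup V_3$. Then $P(V_2,W)=o(n)$ and $P(V_2,V_2)=\Omega(n)$, and $P(W,W)=\Omega(n)$ by \eqref{C1}. Moreover $P_{ai}\le\Delta/|V_2|=o(1)$ for $a\in V_2$ and $i\in W$. Summing \eqref{switch} over $a,b\in V_2$ and $i,j\in W$ gives
\[
P(V_2,V_2)P(W,W)\le(1+o(1))P(V_2,W)^2,
\]
a contradiction. So \eqref{energy} holds.

A root of type $i$ contributes at most $h+g_i(y_i')-g_i(y_i)$ to $n(M_h(\pi)-\theta(\sigma))$, where $g_i(t)=1-(1-t/d_i)^{d_i}$. For $i\in V'$ we have $g_i'\le2f_i'$, so this is at most $h+2u_i$. Since $u_i\le z_i+\tau_i$, \eqref{energy} gives $\sum u_i^2=o(n)$, and hence $\sum u_i=o(n)$.

For a root $a\in V_1$ the contribution is at most $3h+z_a$. It remains to bound
\[
Z=\sum_{a\in V_1}z_a=\sigma\sum_i\ell_iu_i .
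\]
For distinct $a,b\in V_1$ and distinct $i,j\in V'$, \eqref{switch} gives $P_{ai}P_{bj}\le P_{ab}P_{ij}+P_{ai}P_{bj}(P_{ab}+P_{ij})$. Multiply by $\sigma^2u_iu_j$ and sum. The omitted terms with $a=b$ add at most $n$ to $Z^2$, and those with $i=j$ add at most $\sigma^2\sum\ell_i^2\le\pi\Delta n$. Writing $\xi_i=\ell_iu_i$, we obtain
\[
Z^2\le n\sum_iu_iz_i+\sigma^2\langle\xi,P\xi\rangle+\pi\Delta n+2n .
\]
By Lemma~\ref{dual}, $\sigma^2\langle\xi,P\xi\rangle\le2\sigma\sum\ell_i^2\le2\pi\Delta n$. So $Z=o(n)$, and the proposition follows.\qed

\section{The threshold}\label{thrsec}

We now prove Theorem~\ref{threshold}. Part (i) holds because the expected number of non-isolated vertices of $G_{p,q}$ is at most $q\sum\min(1,w_i)$.

\medskip\noindent\textbf{Part (iii).}
Here $p=\pi n/N\to0$, so \eqref{C2} holds. By Theorem~\ref{size}, $G_{p,q}$ is subcritical exactly when $\theta(\pi)\to0$. If $\limsup\pi\la(P)\le1$, choose $h\to0$ with $(1-h)\pi\la(P)<1$. Then $\theta((1-h)\pi)=0$, and Proposition~\ref{branching} gives $\theta(\pi)\to0$.

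Conversely, let $\theta(\pi)\to0$, and use the notation of Lemma~\ref{dual} with $\sigma=\pi$. Then $y_i\le\pi\sum_jr_j\le\pi n\theta(\pi)=o(1)$ for all $i$. So $c_i\to1$ uniformly over the vertices with $d_i\ge\sqrt n$. By Lemma~\ref{dual}, the restriction of $\pi P$ to these vertices has largest eigenvalue at most $1+o(1)$. The remaining entries of $\pi P$ have Frobenius norm $O(\pi n^{3/4})=o(1)$. Hence $\limsup\pi\la(P)\le1$.

\medskip\noindent\textbf{Part (ii).}
Suppose first that \eqref{C2} fails. Then, for some $\eps>0$ and along a subsequence, there are $\lceil\eps/q\rceil$ vertices with $pd_i\ge\eps n$. They have $w_i\ge\eps N\to\infty$, and the sum of their $w_i$ is at least $\eps^2n$, so \eqref{UI} fails. With probability at least $1-e^{-\eps}$ one of them is retained. The expected number of them that are retained with degree less than $\eps N/2$ is $O(e^{-\eps N/8})$. So $G_{p,q}$ is not subcritical, in agreement with the theorem.

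From now on we assume \eqref{C2}, and we must decide whether $\theta(\pi)\to0$. By Proposition~\ref{branching},
\begin{equation}\label{equiv}
\lim_{h\to0}\limsup_{n\to\infty}|M_h(\pi)-\theta(\pi)|=0 .
\end{equation}

Suppose that \eqref{UI} fails. Along a subsequence there are $K_n\to\infty$ such that $Z=\{i:w_i>K_n\}$ satisfies $\pi d(Z)=\Omega(n)$. If $\pi m/n\to\infty$, then $\theta(\pi)$ is bounded away from $0$ by \eqref{dense} and \eqref{equiv}. So assume that $\pi m=O(n)$. Then there is a constant $C$ with $\sum_{w_i\le C}w_i=\Omega(n)$.

Order the vertices by increasing degree. Let $A$ be the longest initial segment on which $w_i\le C$ and for which $d(A)\le d(Z)/2$. Then $\pi d(A)=\Omega(n)$ and $P(V\setminus A,Z)\ge d(Z)/2$. For $a\in A$ with $d_a\ge1$, summing \eqref{mlr} over $i\notin A$ gives
\[
\frac{P(a,Z)}{d_a}\ge\frac{d(Z)}{8m}=\Omega(1).
\]
So a root of type $a$ has a child with type in $Z$ with probability $\Omega(w_a)$. The number of children of that child tends to infinity in probability. Thus $\liminf M_h(\pi)$ is bounded below by a positive constant that does not depend on $h$. By \eqref{equiv}, $\theta(\pi)$ does not tend to $0$.

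Finally, suppose that \eqref{UI} holds. Pass to any subsequence along which $\pi\to\pi_0$ and the empirical law of the $w_i$ converges to that of a random variable $W$. Then $2\pi m/n\to\ex W\in(0,\infty)$. Let $U=\{i:w_i\le K_n\}$, where $K_n\to\infty$ and $K_n^2=o(\pi n)$. Then $P(U,U)=(1-o(1))2m$. By \eqref{entry}, $P_{ab}\le(1+o(1))d_ad_b/2m$ uniformly for $a,b\in U$. The matrices $P$ and $(d_id_j/2m)$ have the same total sum, so
\[
\sum_{i,j}\Big|P_{ij}-\frac{d_id_j}{2m}\Big|=o(m).
\]
By \eqref{UI} and \eqref{visits}, we may therefore give each child type $j$ with probability $d_j/2m$, changing $M_h(\pi)$ by only $o(1)$.

With a uniformly random root, this process converges to a Galton--Watson process with a modified first generation. The root has a child with positive probability, and later generations have mean offspring $\ex[W(W-\pi_0)]/\ex W$, which may be infinite. The offspring is identically $1$ only if $\pi_0=1$ and $W\in\{0,2\}$ almost surely, which \eqref{C1} excludes. By \eqref{equiv}, $\theta(\pi)$ tends to the survival probability of this process. So $\theta(\pi)\to0$ along the subsequence if and only if $\ex[W(W-\pi_0-1)]\le0$.

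The function $w(w-\pi-1)$ is non-positive up to $w=1+\pi$ and positive afterwards. Hence this inequality holds along all such subsequences exactly when \eqref{MRc} holds.\qed

\end{document}
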